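# Dynamic Estimation of Non-Parametric Choice Models in Time $2^{\tilde O(n^{6/25})}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how much computation is needed to predict choices among $n$ items as well as the best probability distribution over rankings. Existing estimation methods bound their number of iterations, but each iteration is NP-hard. We give a deterministic algorithm that comes within $\epsilon$ of the best model with $2^{\tilde O(n^{6/25})}$ observations and operations, where the exponent depends only polylogarithmically on $1/\epsilon$. The assortments may follow any schedule or any unknown distribution, and the choices need not come from a model. For assortments of size at most $s$, the bound is $2^{\tilde O(s^{3/7})}$. The main tool is a sieve that adapts to the assortments and improves on the square-root cost of Chebyshev approximation. As special cases, we improve the $2^{\tilde O(n^{1/3})}$ bounds for agnostic learning of disjunctions and for distribution-free learning of DNF formulas.

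## 1. Introduction

A non-parametric choice model represents a population by a probability distribution over the rankings of $n$ items. A customer draws a ranking and takes the highest-ranked item on offer. These models include all random utility models, and they let a seller predict demand without committing to a parametric form of substitution (Farias et al. 2013).

The price of this generality is computation. Ho-Nguyen and Kılınç-Karzan (2017) showed how to fit such a model while data arrive, with explicit convergence rates. Every iteration of their method, however, solves an NP-hard problem over rankings. In this paper we ask for a guarantee on the *total* work needed to predict as well as the best model, with no structural assumption on the assortments.

**Related Literature.** Three lines of work bear on this question.

*Optimizing over rankings.* The same hard subproblem appears in constraint sampling (Farias et al. 2013) and column generation (van Ryzin and Vulcano 2015). Dynamic programming over subsets solves it in about $2^n$ steps. It is tractable for specially structured assortments (Jagabathula and Rusmevichientong 2019). Approximate fitting is also tractable when all assortments of a fixed constant size are observed (Chierichetti et al. 2023). If the learner may choose the assortments, those of size $O(\sqrt n)$ determine the model approximately (Chierichetti et al. 2024).

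*Predicting without fitting.* A ranking that lists a set $B$ and then a no-choice option computes the disjunction of $B$. Our problem therefore contains agnostic learning of disjunctions (cf. Kanade and Steinke 2014). For that problem, polynomial regression takes time $2^{\tilde O(\sqrt n)}$ (Kalai et al. 2008), and $2^{\tilde O(\sqrt s)}$ on sets of size $s$. Diakonikolas et al. (2025) and Chen et al. (2026) reduced the first bound to $2^{\tilde O(n^{1/3})}$.

Our problem also contains distribution-free learning of DNF formulas. There the $2^{\tilde O(n^{1/3})}$ algorithm of Klivans and Servedio (2004) has remained the fastest known; see Chandrasekaran et al. (2026). Features fixed in advance cannot beat it (Razborov and Sherstov 2010), although data-dependent methods do so on a special family of formulas (Patel 2026). Polynomial time is impossible under an assumption on refuting random formulas (Daniely and Shalev-Shwartz 2016).

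*Set disjointness.* An item is chosen exactly when the assortment is disjoint from the set of items ranked above it. Under product distributions, the communication complexity of disjointness is about $\sqrt n$ classically (Babai et al. 1986) and about $n^{1/4}$ for quantum protocols (Bottesch et al. 2015). Protocols yield low-rank approximations, which suggests $1/4$ as a natural limit for the exponent. Our result goes below it.

**Contributions and Outline.** Section 2 states our estimation guarantee and reduces it to an approximation theorem for disjointness. The table gives the logarithm of the running time for three special cases, up to polylogarithmic factors.

| Distribution-free problem | Best previous bound known to us | This paper |
|---|---|---|
| Agnostic learning of disjunctions | $n^{1/3}$ | $n^{6/25}$ |
| PAC learning of polynomial-size DNF | $n^{1/3}$ | $n^{6/25}$ |
| Agnostic learning of monotone disjunctions on sets of size $\le s$ | $s^{1/2}$ | $s^{3/7}$ |

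Section 3 describes how protocols generate features. Section 4.1 treats small sets by an adaptive sieve, and Section 4.2 reduces arbitrary sets to small ones. Section 5 concludes. All proofs are in Appendix A.

**Notation.** We write $[n]=\{1,\dots,n\}$ with $n\ge2$, $\mathbb I$ for an indicator, and $\Delta(A)$ for the probability simplex on $A$. For a vector $x$ and a set $S$, $x(S)=\sum_{i\in S}x_i$. The Euclidean norm of a vector, matrix or tensor is $\|\cdot\|$. Accuracy parameters lie in $(0,1/2]$. In Section 2.1, $\tilde O$ hides a polynomial in $\log(n/\epsilon)$. From Section 2.2 on, it hides a polynomial in $\log(n\log(2T)/\delta)$.

## 2. Estimating a Choice Model from Arbitrary Assortments

### 2.1. Model, Data and Guarantees

Let $\lambda$ be a distribution over rankings of $[n]$. For a nonempty assortment $A$, the vector $x_\lambda(A)\in\Delta(A)$ gives the probability that each item is ranked first within $A$.

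We are given a schedule of assortments $A_1,\dots,A_T$, each of size at most $s\le n$. In period $t$ we announce a prediction $x_t\in\Delta(A_t)$. A convex loss $\ell_t$ on $\Delta(A_t)$ is then revealed through a subgradient at $x_t$ with entries in $[-1,1]$. The losses may be chosen by an adversary. Examples are $\frac12\|x-e_{i_t}\|^2$ for an observed choice $i_t$, and $\|x-p_t\|_1$ for observed frequencies $p_t$. Put
$$\rho=\min\{n^{6/25},\,s^{3/7}\}.$$

**Theorem 1.** *There are $T_0=2^{\tilde O(\rho)}$ and a deterministic algorithm with the following property. For every $T\ge T_0$, every schedule and every sequence of losses, the algorithm runs in total time $T\cdot2^{\tilde O(\rho)}$ and satisfies*
$$\frac1T\sum_{t\in[T]}\ell_t(x_t)\le\inf_\lambda\frac1T\sum_{t\in[T]}\ell_t\big(x_\lambda(A_t)\big)+\epsilon .$$

No schedule is needed when the observations are independent.

**Corollary 1.** *Let $(A,\ell)$ have any distribution on assortments of size at most $s$ and losses as above. From $2^{\tilde O(\rho)}$ independent observations one obtains a predictor $\hat x(\cdot)$, evaluable in time $2^{\tilde O(\rho)}$, such that for a fresh observation*
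$$\mathbb E\,\ell(\hat x(A))\le\inf_\lambda\mathbb E\,\ell(x_\lambda(A))+\epsilon .$$
*If the observations are choices generated by a model $\lambda^*$, the same resources give $\mathbb E\|\hat x(A)-x_{\lambda^*}(A)\|_1\le\epsilon$.*

**Corollary 2.** *The following hold under every distribution.*

*(a) DNF formulas with $z$ terms over $n$ variables are PAC learnable, with error $\epsilon$ and confidence $1-\delta$, in time $2^{n^{6/25}\operatorname{polylog}(nz/(\epsilon\delta))}$.*

*(b) Decision lists, including disjunctions, are agnostically learnable in time $2^{\tilde O(n^{6/25})}$, by a randomized classifier with expected excess error at most $\epsilon$.*

*(c) For monotone disjunctions on inputs with at most $s$ ones, the time in (b) can be taken to be $2^{\tilde O(s^{3/7})}$.*

**Remark 1.** The algorithm outputs choice probabilities, and these need not be induced by a single distribution over rankings. This freedom is what avoids the NP-hard subproblem. The bounds are asymptotic and their constants are very large, so we make no claim of practical efficiency.

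### 2.2. Choice Estimation as Approximation of Disjointness

Let $B_{\sigma,i}$ be the set of items that ranking $\sigma$ places above $i$. For $i\in A$,
$$x_\lambda(A)_i=\mathbb E_{\sigma\sim\lambda}\,\mathbb I(A\cap B_{\sigma,i}=\emptyset).\tag{1}$$
It therefore suffices to find a few features of the scheduled assortments whose span approximates every disjointness indicator.

**Definition 1.** A function $F(t,B)$ has *cost* $c$ if
$$F(t,B)=\sum_{\omega\in\Omega}\phi_\omega(t)\,\theta_\omega(B),\qquad|\Omega|\le2^c,\quad|\phi_\omega(t)|\le1,\quad|\theta_\omega(B)|\le2^c,$$
where the features $\phi_\omega(t)$ are rational and computable from the schedule in time $(nT)^{O(1)}2^{O(c)}$. The coefficients $\theta_\omega(B)$ need not be efficiently computable.

**Theorem 2.** *For every schedule and every $\delta$, there is a function $F$ of cost $\tilde O(\rho)$ such that, for all $B\subseteq[n]$,*
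$$\sum_{t\in[T]}\big|F(t,B)-\mathbb I(A_t\cap B=\emptyset)\big|\le\delta T .$$

Theorem 1 follows by online gradient descent on these features.

## 3. A Protocol Framework for Constructing Features

Cost behaves well under the operations we need.

**Lemma 1.** *(a) Costs add under products.*

*(b) Suppose each $F_u$ has cost $c$, there are at most $2^{c'}$ indices $u$, the $\alpha_u$ are computable with $|\alpha_u|\le1$, and $|\beta_u|\le2^{c'}$. Then $\sum_u\alpha_u(t)\beta_u(B)F_u(t,B)$ has cost $c+c'$.*

*(c) If a polynomial $P$ of degree $d$ is bounded by $2$ on $[0,1]$, its coefficients have absolute sum $2^{O(d+1)}$. If $F$ has cost $c$, then $P(F)$ has cost $O((d+1)(c+1))$.*

We describe constructions as protocols between two fictitious players who both know the schedule. The *seller* holds $t$, and her messages must be computable. The *customer* holds $B$, and his messages are unrestricted, because the algorithm enumerates all of them.

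In a deterministic protocol, the *cell* of a transcript is the set of $t$ consistent with the seller's messages. For fixed $B$, the protocol successively refines a partition of $[T]$ into cells. If it exchanges $c'$ bits and then outputs a function of cost $c$, the result has cost $c+O(c')$ by Lemma 1(b).

We amplify small probabilities with Chebyshev polynomials, as in Nisan and Szegedy (1994).

**Lemma 2.** *For $\gamma\in(0,1]$ there is a polynomial $P:[0,1]\to[0,1]$ of degree $d=O(\gamma^{-1/2}\log(1/\delta))$ with*
$$(1-\delta)\min\{1,x/\gamma\}\le P(x)\le d^2x .$$

We call $P$ a $(\gamma,\delta)$-*amplifier*.

## 4. Deriving Features from the Framework

### 4.1. An Adaptive Sieve for Small Sets

We allow each player to hold a small set, as Section 4.2 will require. The customer's input is now a pair $(B,Y)$.

**Theorem 3.** *Let $A_1,\dots,A_T\subseteq[n]$ be arbitrary, and let $X_1,\dots,X_T\subseteq[n]$ be given sets of size at most $s$. There is a function $F$ of cost $\tilde O(s^{3/7})$ such that, for all $B,Y\subseteq[n]$ with $|Y|\le s$,*
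$$\sum_{t\in[T]}\big|F(t,(B,Y))-\mathbb I(X_t\cap B=\emptyset,\ A_t\cap Y=\emptyset)\big|\le\delta T .$$

An amplifier applied to the size of the intersection gives cost $\tilde O(\sqrt s)$. Polynomials of lower degree fail because rare large intersections make them blow up.

We instead use inclusion–exclusion, but only on items that remain unlikely given the items already in a term. The few items that have become likely are handled by a bounded polynomial. This split resembles the dependency neighborhoods of the Chen–Stein method (Arratia et al. 1989). We keep the neighborhoods small by conditioning, in the spirit of correlation rounding (Raghavendra and Tan 2012) and of the elimination steps of Diakonikolas et al. (2025).

Set
$$K=\lceil s^{2/7}\rceil,\qquad m=K^3,\qquad\zeta=1/(8m).$$
For a cell $\mathcal C$, let $p_j$ and $q_j$ be the fractions of $t\in\mathcal C$ with $j\in A_t$ and with $j\in X_t$, respectively. Say that $t$ *overloads* a set $N$ if $|X_t\cap N|\ge\max\{m,4q(N)\}$. In the next two lemmas, $k\ge1$ and $M\ge0$ are integers of size $\tilde O(K^2)$.

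**Lemma 3.** *Given $\mathcal C$ and $k$, one can compute a family $\mathcal N$ of $2^{\tilde O(k)}$ sets with the following property. Let $\mathcal C^\circ$ consist of the $t\in\mathcal C$ that overload no set of $\mathcal N$. For every $M$ there is $F_M$ of cost $\tilde O(k+\sqrt{Mk})$ with $|F_M|\le2(nM+1)^k$ on $\mathcal C^\circ$ and, for all $B$,*
$$\sum_{t\in\mathcal C^\circ}\big|F_M(t,B)-(1-\zeta)^{M|X_t\cap B|}\big|\le2^{1-k}e^{16\zeta Mq(B)}|\mathcal C| .$$

**Lemma 4.** *Let $w>0$ be a vector with $w(A_t)\le W$ for all $t\in\mathcal C$. Given $k$ and $M$, one can compute at most $(nM+1)^k$ test vectors $h\in[0,1]^n$ and a function $G_M$ of cost $\tilde O(k+\sqrt{Mk})$ with the following property. If*
$$h(Y)\le4\langle w,h\rangle+m\tag{2}$$
*for every test vector, then*
$$\sum_{t\in\mathcal C}\big|G_M(t,Y)-(1-\zeta)^{M|A_t\cap Y|}\big|\le2^{1-k}e^{16\zeta MW}|\mathcal C| .$$

The following protocol reaches a cell in which both lemmas are effective. It maintains a public vector $w$, initially $w_j=1/n$. Each round begins with the seller saying whether $w(A_t)>4K^2$. In the resulting cell $\mathcal C$, the first applicable rule is carried out.

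1. **Probe.** If $q(B)>K^2$ or $p(Y)>K^2$, the players examine one well-chosen item. They output $0$ if it shows that $X_t\cap B$ or $A_t\cap Y$ is nonempty.
2. **Shrink.** If $w(A_t)>4K^2$, set $w_j\leftarrow(1-p_j/2)w_j$ for all $j$.
3. **Grow.** If a test vector $h$ violates (2), the customer names it, and $w_j\leftarrow(1+h_j)w_j$ for all $j$.
4. **Split.** If $t$ overloads a set of $\mathcal N$, the seller names the first such set.
5. **Stop.** Output a linear combination of products $F_MG_M$.

We will take $k=\tilde O(K)$. There are about $s/K^2$ uses of rules 1 and 2, each costing $O(\log n)$ bits. There are about $s/K^3$ uses of rules 3 and 4, each costing $\tilde O(K)$ bits. Rule 5 costs $\tilde O(K^{3/2})$. All three totals are $\tilde O(s^{3/7})$.

### 4.2. Reducing Arbitrary Sets to Small Sets

Fix $\eta=1/200$. A *direction* is a rational vector $a\ge0$ with $\|a\|\le1$. It expresses a public guess about where a common item lies.

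Given $a$ and a finite set $V$ of directions, a *cover* of $S\subseteq[n]$ is a distribution $\pi$ on $V$ such that
$$\mathbb E_{v\sim\pi}\,v_i\ge(1+\eta)a_i\qquad\text{for all }i\in S .$$
A set with no cover is *stuck*. A player who has a cover can improve the guess on every item of his or her set. The next result says that if neither player can, their sets almost always intersect.

**Proposition 1.** *Given a direction $a$, weights $\mu_t\ge0$ and $\delta$, one can compute a set $V$ of $2^{\tilde O(1)}$ directions such that, for every stuck $B$,*
$$\sum_{t:\ A_t\text{ stuck},\ A_t\cap B=\emptyset}\mu_t\le\delta\sum_t\mu_t .$$

The proof uses a Hilbert-space form of the positivity argument of Kelley and Meka (2023), together with the approachability iteration of Blackwell (1956). The set $V$ is built from the assortments alone, which is what makes the construction algorithmic.

Following covers at random gives a cheap test with a small success probability.

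**Lemma 5.** *Given $a$, $\mu$ and $\delta$, there is $Q(t,B)\in[0,1]$ of cost $\tilde O(1)$ such that:*

*(i) $Q(t,B)\ge a_i/2$ whenever $i\in A_t\cap B$ and $a_i\ge n^{-1/2}$;*

*(ii) $\sum_{t:A_t\cap B=\emptyset}\mu_tQ(t,B)\le\delta\sum_t\mu_t$ for every $B$.*

To prove Theorem 2, we classify an item $i$ by the ratios $v_i/a_i$ through which it is covered.

- For ratios up to $n^{6/25}$, the player names enough samples from the cover to make progress with certainty.
- For ratios between $n^{6/25}$ and $n^{11/25}$, two nested amplifications of Lemma 5 find the item.
- Only $O(n^{14/25})$ items can rely on larger ratios. We pass them to Theorem 3, at cost $\tilde O((n^{14/25})^{3/7})=\tilde O(n^{6/25})$.

**Remark 2.** The tests of this subsection take values in $[0,1]$, like acceptance probabilities, and on their own they stop at the exponent $1/4$. The gain comes from the sieve, whose output can be exponentially large on rare inputs while its average error stays small.

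## 5. Conclusions

Prediction that competes with every non-parametric choice model is possible in time $2^{\tilde O(n^{6/25})}$, with no structural assumption on assortments or choices. The same algorithm improves the best known bounds for learning disjunctions and DNF formulas.

We have no matching lower bound, and no reason to believe that $6/25$ or $3/7$ is optimal. A smaller exponent in Theorem 3 would improve both. We also leave open the case of assortments that are chosen adversarially and revealed one at a time.

## Appendix A. Proofs

We first derive the estimation results from Theorem 2, and prove that theorem last. We take all accuracy parameters to be reciprocals of integers.

**Proof of Theorem 1.** By cutting the schedule into blocks, we may assume $T_0\le T<2T_0$. Apply Theorem 2 with $\delta=\epsilon/(8n)$, and let $c$ be the cost.

For $\Theta\in\mathbb R^{n\times\Omega}$, let $y_t(\Theta)$ be the restriction of $\Theta\phi(t)$ to $A_t$. Let $\Theta_\lambda$ have $i$th row $\mathbb E_{\sigma\sim\lambda}\theta(B_{\sigma,i})$. By (1),
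$$\sum_t\|y_t(\Theta_\lambda)-x_\lambda(A_t)\|_1\le n\delta T,\qquad\|\Theta_\lambda\|^2\le n2^{3c}.$$

The $\ell_1$-distance from $y$ to $\Delta(A_t)$ is $D_t(y)=\max\{\|y\|_1-1,\ 1-y(A_t)\}$. It is attained at the normalized positive part of $y$, or at any point of the simplex if $y\le0$. We predict this nearest point $x_t$ for $y=y_t(\Theta_t)$.

Let $g_t$ be the revealed subgradient, rounded toward zero to multiples of $\epsilon/8$. Following Cutkosky and Orabona (2018), define the convex function
$$L_t(\Theta)=\langle g_t,y_t(\Theta)\rangle+D_t(y_t(\Theta)).$$
Since $\|g_t\|_\infty\le1$,
$$\ell_t(x_t)-\ell_t(x_\lambda(A_t))\le\langle g_t,x_t-x_\lambda(A_t)\rangle+\tfrac\epsilon4\le L_t(\Theta_t)-L_t(\Theta_\lambda)+2\|y_t(\Theta_\lambda)-x_\lambda(A_t)\|_1+\tfrac\epsilon4 .$$

Subgradients of $L_t$ have squared norm at most $4n2^c$. Online gradient descent from $\Theta_1=0$ with step $\tau=\epsilon/(8n2^c)$ satisfies (Zinkevich 2003)
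$$\sum_t\big(L_t(\Theta_t)-L_t(\Theta_\lambda)\big)\le\frac{\|\Theta_\lambda\|^2}{2\tau}+2\tau n2^cT\le\frac{4n^22^{4c}}\epsilon+\frac{\epsilon T}4 .$$
The total regret is therefore at most $\epsilon T$ once $T\ge16n^22^{4c}/\epsilon^2$. The cost $c$ depends on $T$ only through $\log\log T$, so some $T_0=2^{\tilde O(\rho)}$ suffices. ∎

**Proof of Corollary 1.** Take $T=T_0$ observations. For a query $A$, let $x^{(t)}(A)$ be the period-$t$ prediction of Theorem 1 when $A_t$ is replaced by $A$ in the schedule. This prediction does not use $\ell_t$. Put $\hat x=\frac1T\sum_tx^{(t)}$.

Replacing the $t$th observation by a fresh one preserves the joint distribution, so $\mathbb E\,\ell(x^{(t)}(A))=\mathbb E\,\ell_t(x_t)$. Convexity and Theorem 1 give the first claim.

For the second, use the loss $\frac12\|x-e_i\|^2$ and accuracy $\epsilon^2/(2n)$. The expected excess loss equals $\frac12\mathbb E\|\hat x(A)-x_{\lambda^*}(A)\|^2$, and $\|\cdot\|_1\le\sqrt n\|\cdot\|$. ∎

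**Proof of Corollary 2.** (a) The items are the $2n$ literals and an item $0$. An input becomes the assortment consisting of $0$ and its false literals. A term becomes a ranking that starts with its literals, followed by $0$. The uniform mixture over terms gives item $0$ probability zero on negative examples and at least $1/z$ on positive ones.

Use the loss $x_0$ for negative examples and $\max\{0,1/z-x_0\}$ for positive ones. The mixture has zero loss. Classify an input as positive when $\hat x_0\ge1/(2z)$, so that every mistake incurs loss at least $1/(2z)$. Now apply Corollary 1 with accuracy $\epsilon\delta/(2z)$, and then Markov's inequality.

(b) The items are the rules "if $l$, output $b$", where $l$ is a literal or the constant true. An input becomes the set of rules whose condition holds. Rankings then correspond to decision lists. Take as loss the probability placed on rules with the wrong output, and classify by sampling a rule from $\hat x$.

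(c) An input becomes the set of its ones together with an item $0$. A monotone disjunction ranks its variables first and $0$ next. Treat the choice of $0$ as output false, and argue as in (b). ∎

**Proof of Lemma 1.** Parts (a) and (b) follow by multiplying out. For (c), the coefficients of $P$ in the shifted Chebyshev basis are at most $4$ in absolute value. By the three-term recurrence, the $j$th basis polynomial has absolute coefficient sum at most $7^j$. Now apply (a) and (b). ∎

**Proof of Lemma 2.** Let $C_j$ be the Chebyshev polynomial of degree $j$, and set
$$P(x)=1-\big(C_j(1+\gamma-x)/C_j(1+\gamma)\big)^2 .$$
This maps $[0,1]$ into $[0,1]$, and $P(0)=0$. Since $C_j(1+\gamma)\ge\frac12(1+\sqrt{2\gamma})^j$, a suitable $j=O(\gamma^{-1/2}\log(1/\delta))$ gives $P\ge1-\delta$ on $[\gamma,1]$.

On $[1,\infty)$ the function $C_j$ is positive and convex, so $P$ is concave on $[0,\gamma]$. This proves the lower bound. The Markov brothers' inequality gives $|P'|\le d^2$ on $[0,1]$, which proves the upper bound. ∎

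**An expansion used for Lemmas 3 and 4.** The case $M=0$ is trivial, so let $M\ge1$. For a set $S$ and an integer vector $r\ge0$ with $r_j\ge1$,
$$(1-\zeta)^{r(S)}=(1-\zeta)^{(r-e_j)(S)}-\zeta\,\mathbb I(j\in S)\,(1-\zeta)^{(r-e_j)(S)}.\tag{3}$$

We build a tree whose nodes are triples $(l,U,r)$, where $l$ is the depth and $|U|\le l$. The root is $(0,\emptyset,M\mathbf 1)$. At a node of depth $l<k$ we perform a sequence of unit *decrements* of $r$, to be specified, ending at a residual vector $r^\circ$. A decrement of coordinate $j$ creates the child $(l+1,U\cup\{j\},r')$, where $r'$ is the vector just after that decrement.

The tree has at most $(nM+1)^k$ nodes. Repeated use of (3) gives
$$\Big|(1-\zeta)^{M|S|}-\sum_{\text{depth }l<k}(-\zeta)^l\,\mathbb I(U\subseteq S)(1-\zeta)^{r^\circ(S)}\Big|\le\sum_{\text{depth }k}\zeta^k\,\mathbb I(U\subseteq S).\tag{4}$$

Suppose that $r^\circ(S)\le4mM$ in every nonzero term on the left. Then $(1-\zeta)^{r^\circ(S)}=e^{-x}$ with $0\le x\le2\zeta\cdot4mM=M$. We use the following fact (Sachdeva and Vishnoi 2014, Theorem 4.1): on $[0,M]$, the function $e^{-x}$ is within $\xi$ of a polynomial of degree $O\big(\sqrt{\max\{M,\log(1/\xi)\}\log(1/\xi)}\big)$.

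Substitute this polynomial, with $\xi=2^{-k}(nM+1)^{-k}$, in every term. Call the resulting sum the *sieve* of the tree. The substitution adds at most $2^{-k}$ to the error in (4), and the sieve is bounded by $2(nM+1)^k$.

If $S$ is the intersection of a seller's set and a customer's set, then $r^\circ(S)/(4mM)$ has cost $O(\log n)$, and $\mathbb I(U\subseteq S)$ is a product of one factor for each player. By Lemma 1, the sieve has cost $\tilde O(k+\sqrt{Mk})$.

**Proof of Lemma 3.** *The family.* Start with $\mathcal C'=\mathcal C$, and keep $q$ fixed throughout. Let $\kappa(U)$ count the $t\in\mathcal C'$ with $U\subseteq X_t$. For each $U$ with $|U|<k$ and $\kappa(U)>0$, add to $\mathcal N$ the set
$$N(U)=\{j:\kappa(U\cup\{j\})>8q_j\kappa(U)\}.$$
If $q(N(U))\le m/4$ for all these $U$, stop. Otherwise delete from $\mathcal C'$ every $t$ that overloads a set of $\mathcal N$, recompute $\kappa$, and repeat.

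Suppose that $N=N(U)$ has $q(N)>m/4$. Among the $t$ counted by $\kappa(U)$, the quantity $|X_t\cap N|$ has average at least $8q(N)$ and maximum at most $s$. It is therefore at least $4q(N)>m$ for a fraction at least $4q(N)/s\ge1/s$ of them, and these are deleted. Each $U$ can thus prevent stopping at most $s\ln T+1$ times, which gives $|\mathcal N|=2^{\tilde O(k)}$.

At termination $\mathcal C^\circ\subseteq\mathcal C'$. Moreover, $|X_t\cap N(U)|<m$ for every $t\in\mathcal C^\circ$ and every final set $N(U)$.

*The tree.* Nodes with $\kappa(U)=0$ contribute nothing on $\mathcal C^\circ$ and are discarded. At any other node, decrement every coordinate outside $N(U)$ to zero. For $S=X_t\cap B$ and $t\in\mathcal C^\circ$ we then have $r^\circ(S)\le mM$. Let $F_M$ be the sieve of this tree.

To bound the right side of (4), define
$$\Gamma(l,U,r)=\zeta^l\kappa(U)\prod_{j\in B}(1+16\zeta q_j)^{r_j}.$$
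For $j\in B\setminus N(U)$, the definition of $N(U)$ gives
$$\Gamma(l+1,U\cup\{j\},r-e_j)\le\tfrac12\big(\Gamma(l,U,r)-\Gamma(l,U,r-e_j)\big).$$
These differences telescope. Hence the children of a node that are created by items of $B$ carry at most half of its $\Gamma$.

Only nodes with $U\subseteq B$ contribute to the right side of (4). Summed over $t\in\mathcal C^\circ$, that side is therefore at most $2^{-k}\Gamma(\text{root})\le2^{-k}e^{16\zeta Mq(B)}|\mathcal C|$. Adding the substitution error proves the lemma. ∎

**Proof of Lemma 4.** This time define
$$\Gamma(l,U,r)=\zeta^l\sum_{t\in\mathcal C:\ U\subseteq A_t}\ \prod_{j\in A_t}(1+16\zeta w_j)^{r_j}.$$
Nodes with $\Gamma=0$ contribute nothing on $\mathcal C$ and are discarded.

At any other node, let $b_j$ be the total $\Gamma$ of the children created so far by coordinate $j$, divided by the node's own $\Gamma$. For $j=1,\dots,n$ in turn, decrement $r_j$ as long as $r_j>0$ and $b_j<\zeta$. Each child adds at most $\zeta$ to $b_j$, so finally $b_j<2\zeta$. The test vector of the node is $h=b/(2\zeta)$.

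For each decrement we have the identity
$$\Gamma(l,U,r)-\Gamma(l,U,r-e_j)=16w_j\,\Gamma(l+1,U\cup\{j\},r-e_j).$$
Telescoping gives $\langle w,b\rangle\le1/16$. If $Y$ satisfies (2), then
$$b(Y)\le4\langle w,b\rangle+2\zeta m\le\tfrac12 .$$

This bound has two consequences. First, $r^\circ_j>0$ implies $b_j\ge\zeta$, so at most $1/(2\zeta)=4m$ items of $Y$ have $r^\circ_j>0$. Thus $r^\circ(A_t\cap Y)\le4mM$, and we may take $G_M$ to be the sieve with $S=A_t\cap Y$.

Second, the children created by items of $Y$ carry at most half of their parent's $\Gamma$. The right side of (4), summed over $t\in\mathcal C$, is therefore at most $2^{-k}\Gamma(\text{root})\le2^{-k}e^{16\zeta MW}|\mathcal C|$. Adding the substitution error proves the lemma. ∎

**Proof of Theorem 3.** Fix $(B,Y)$, and consider the protocol of Section 4.1 with $t$ uniform on $[T]$. We first bound the number of rounds, in a way that does not depend on $\mathcal N$ or on the test vectors.

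*Probes.* If $p(Y)>K^2$, the customer names $j\in Y$ with $p_j>K^2/s$, and the seller says whether $j\in A_t$. Otherwise $q(B)>K^2$. Then for some position $i\in[s]$, the $i$th smallest item of $X_t$ lies in $B$ for more than a fraction $K^2/s$ of the cell. The customer names $i$, the seller sends that item if it exists, and the customer says whether it lies in $B$.

Each probe ends the protocol, with the correct output, with conditional probability at least $K^2/s$. Except with probability $\delta$, there are at most $1+(s/K^2)\ln(1/\delta)$ probes.

*Shrink and grow steps.* The potential $\Phi=\sum_{j\in Y}\ln w_j-w([n])$ starts at or above $-s\ln n-1$ and is never positive.

In a shrink step, $\langle w,p\rangle>4K^2$ and $p(Y)\le K^2$. Using $\ln(1-x/2)\ge-x$ on $[0,1]$, we see that $\Phi$ rises by at least $\frac12\langle w,p\rangle-p(Y)\ge K^2$. In a grow step, using $\ln(1+x)\ge x/2$, it rises by at least $\frac12h(Y)-\langle w,h\rangle\ge m/4$. So there are $O(s\log n/K^2)$ shrink steps and $O(s\log n/m)$ grow steps.

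*Splits.* The potential $\Psi=\sum_jq_j\ln(1/q_j)$ of the current cell lies in $[0,s\ln n+1]$. When a message divides a cell into parts with marginals $q'$, the expected decrease of $\Psi$ is
$$\mathbb E\sum_j\big(q'_j\ln(q'_j/q_j)-q'_j+q_j\big),$$
and every summand is nonnegative.

A part that names $N$ has $q'(N)\ge\max\{m,4q(N)\}$. By the log-sum inequality, its summands over $N$ total at least $q'(N)(\ln4-1)\ge m/3$. From any state, the expected number of further splits is therefore at most $H=3(s\ln n+1)/m$. Applying Markov's inequality repeatedly, there are at most $\lceil2H\rceil\lceil\log_2(1/\delta)\rceil$ splits, except with probability $\delta$.

We abort with output $0$ when any of these four bounds is exceeded. Aborting contributes error at most $2\delta T$, and it limits the protocol to $R=\tilde O(s^{3/7})$ rounds.

*Stopping.* Let $\delta'=\delta/R$, and let $P$ be a $(1/(2K^2),\delta')$-amplifier. Choose $d=\tilde O(K)$ at least as large as its degree and as $\log_2(1/\delta')$.

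Put $Z=|X_t\cap B|+|A_t\cap Y|$. The number $x=1-(1-\zeta)^{8KZ}$ is zero if $Z=0$, and at least $1-e^{-1/K^2}\ge1/(2K^2)$ otherwise. Hence $\mathbb I(Z=0)$ is within $\delta'$ of
$$1-P(x)=\sum_{M\in\{0,8K,\dots,8Kd\}}c_M(1-\zeta)^{MZ},\qquad\sum_M|c_M|=2^{O(d)}.$$

Use Lemma 3 with $k=k_1$, and Lemma 4 with $k=k_2$ for each of these $M$. This defines the family in rule 4 and the test vectors in rule 3. Rule 5 outputs $\sum_Mc_MF_MG_M$.

When rule 5 applies, we have $t\in\mathcal C^\circ$, $q(B)\le K^2$ and $w(A_t)\le4K^2$ throughout $\mathcal C$, and (2) holds. Also $\zeta M\le d/K^2$. We use the identity $FG-fg=(F-f)g+F(G-g)$, where $f,g\in[0,1]$ are the two targets. It gives
$$\sum_{t\in\mathcal C^\circ}\big|F_MG_M-(1-\zeta)^{MZ}\big|\le\Big(2^{1-k_1}e^{16d}+2^{2-k_2}(nM+1)^{k_1}e^{64d}\Big)|\mathcal C| .$$
Take $k_1=Cd$ and $k_2=\lceil Ck_1\log(nKd)\rceil$ for a large integer constant $C$. The total error on $\mathcal C^\circ$ is then at most $2\delta'|\mathcal C|$. The cells occurring in a given round are disjoint, so all stopping errors sum to at most $2\delta'RT=2\delta T$. Replacing $\delta$ by $\delta/4$ gives the stated accuracy.

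*Cost.* Grow steps and splits use $\tilde O(K)$ bits each. All other messages, including those that say which rule applies, use $O(\log n)$ bits per round. The protocol therefore exchanges $\tilde O(s/K^2+K)$ bits. Since $k_1,k_2=\tilde O(K)$ and $M=\tilde O(K^2)$, the output has cost $\tilde O(K^{3/2})$. Both quantities are $\tilde O(s^{3/7})$.

The cells, families and test vectors are determined by the transcript and are computed by enumerating transcripts. All arithmetic is rational. An update of $w$ multiplies its bit length by $n^{O(1)}\tilde O(1)$ and adds $O(\log T)$ bits. Bit lengths therefore stay below $2^{\tilde O(s^{3/7})}$. ∎

**Proof of Proposition 1.** We may assume $\sum_t\mu_t=1$. We may also assume $\alpha=\|a\|>0$, since no set is stuck when $a=0$. Let $b=(1+\eta)^2$, let $j$ be the least even integer with $j\ge\log_2(2/\delta)$, and put $k=64j$ and $R=n^k$.

*Directions from a tensor.* Let $S$ be a tensor of order $l$. For a sequence $U$ of at most $l$ items, let $S_U$ be the slice whose first indices are fixed to $U$. Consider the unit vectors $e_1,\dots,e_n$, together with the unit vectors
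$$v^U=\big(\|S_{U,i}\|/\|S_U\|\big)_{i\in[n]}\qquad(|U|<l,\ S_U\ne0).$$
Round their entries up to multiples of $\eta/n$ and divide by $1+\eta$. This yields a set $V(S)$ of directions.

Suppose a set is stuck with respect to $V(S)$. By the minimax theorem there is a *witness* $f\ge0$, supported on that set, with $\langle f,v\rangle<(1+\eta)\langle f,a\rangle$ for all $v\in V(S)$. Scale it so that $\langle f,a\rangle=\alpha^2$. Then $f$ has inner product at most $b\alpha$ with each unrounded vector. That is, $f_i\le b\alpha$ and $\sum_if_i\|S_{U,i}\|\le b\alpha\|S_U\|$. Applying the second inequality $l$ times gives
$$|\langle S,f^{\otimes l}\rangle|\le(b\alpha)^l\|S\|.\tag{5}$$

*Approachability.* Let $S_0=0$, of order $k$. For $r=1,\dots,R$, use linear programming to find a witness $f_{t,r}$ for every $A_t$ that is stuck with respect to $V(S_{r-1})$. Set
$$S_r=S_{r-1}+\sum_t\mu_tf_{t,r}^{\otimes k},$$
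where the sum is over those $t$.

Put $\beta=(b\alpha)^k$. The increment has squared norm at most $R\beta^2$. By (5), its inner product with $S_{r-1}$ is at most $\beta\|S_{r-1}\|$. Therefore $\|S_r\|^2\le(\|S_{r-1}\|+\beta)^2+R\beta^2$. Induction gives $\|S_r\|\le\beta(r+\sqrt{rR})$, so $\|S_R\|\le2R\beta$.

*Centering.* Let
$$H=\sum_{r,t}\mu_t(f_{t,r}-a)^{\otimes j}.$$
Each $f_{t,r}-a$ is orthogonal to $a$. Choose $j$ of the $k$ tensor positions, project them onto $a^\perp$, and project the others onto the span of $a$. This maps $S_R$ to a permuted copy of $H\otimes a^{\otimes(k-j)}$. The $\binom kj\ge64^j$ choices give mutually orthogonal projections. Consequently
$$\|H\|\le8^{-j}\alpha^{j-k}\|S_R\|\le2R\,b^k\alpha^j8^{-j}.$$

*Conclusion.* Let $V=V(H)\cup\bigcup_{r<R}V(S_r)$. Suppose $B$ is stuck with respect to $V$, and let $g$ be its witness for $V(H)$. Let $\mu^*$ be the weight that we must bound.

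Each $t$ counted in $\mu^*$ has a witness in all $R$ rounds. For such $t$, disjointness of the supports gives $\langle f_{t,r}-a,g\rangle=-\alpha^2$. All other terms of $\langle H,g^{\otimes j}\rangle$ are nonnegative because $j$ is even. By (5),
$$R\mu^*\alpha^{2j}\le\langle H,g^{\otimes j}\rangle\le(b\alpha)^j\|H\|\le2R\alpha^{2j}(b^{65}/8)^j .$$
Since $b^{65}<2$, we obtain $\mu^*\le\delta$. Finally, $|V|=n^{O(k)}=2^{\tilde O(1)}$. ∎

**Proof of Lemma 5.** Choose $L=O(\log n)$ with $(1+\eta)^{-L}\le1/(2\sqrt n)$. We define a random walk on a tree of depth $L$. A node $u$ carries a direction $a^u$ and factors $\alpha_u(t),\beta_u(B)\in[0,1]$, whose product is the probability of visiting $u$. The root has direction $a$ and both factors equal to $1$.

At a node of depth less than $L$, apply Proposition 1 to $a^u$, with weights $\mu_t\alpha_u(t)$ and accuracy $\delta/L$.

- If $A_t$ has a cover $\pi_t$, move to the child $(1,v)$ with $v\sim\pi_t$. This child has factors $\alpha_u(t)\pi_t(v)$ and $\beta_u(B)$.
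- Otherwise, if $B$ has a cover $\pi_B$, move to the child $(2,v)$ with $v\sim\pi_B$. This child has factors $\alpha_u(t)\mathbb I(A_t\text{ stuck})$ and $\beta_u(B)\pi_B(v)$.
- If both sets are stuck, accept.

Here a missing cover is read as zero, and a child's direction is $v$. The walk rejects at depth $L$. Let $Q$ be the acceptance probability. It has cost $\tilde O(1)$ by Lemma 1(b).

For (ii), Proposition 1 bounds the sum by
$$\frac\delta L\sum_{u:\ \text{depth}<L}\ \sum_t\mu_t\alpha_u(t)\beta_u(B)\le\delta\sum_t\mu_t .$$

For (i), let $i\in A_t\cap B$. Whichever player moves, the expectation of coordinate $i$ of the direction grows by a factor of at least $1+\eta$. Thus $(1+\eta)^{-\text{depth}(u)}a^u_i$ is a submartingale. Since $a^u_i\le1$, we get $a_i\le Q+(1+\eta)^{-L}\le Q+a_i/2$. ∎

**Proof of Theorem 2.** The bound $\tilde O(s^{3/7})$ is Theorem 3 with $X_t=A_t$ and $Y=\emptyset$. For the other bound, add unused items so that $n=\nu^{50}$ for an integer $\nu$. This changes $n$ by at most a constant factor. We must achieve cost $\tilde O(\nu^{12})$.

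The protocol has $L=O(\log n)$ steps, where $(1+\eta/4)^L>\sqrt n$. It starts from the direction with all $a_i=\nu^{-25}$. Let $\delta'=\delta/(2L+2)$.

In each step, apply Proposition 1 with accuracy $\delta'$ to the current direction $a$, with unit weights on the current cell $\mathcal C$. If both sets are stuck, output $0$. Otherwise the *mover* is the seller if she has a cover, and the customer if she does not. Let $\pi$ be the mover's cover.

Consider an item $i$ of the mover's set with $a_i\ge\nu^{-25}$. For $v\sim\pi$, put
$$\xi=v_i/a_i,\qquad\xi'=\xi\,\mathbb I(\nu^{12}<\xi\le\nu^{22}).$$
Since $\mathbb E\xi\ge1+\eta$, the item has at least one of three types:
$$\text{(I)}\ \ \mathbb E\min\{\xi,\nu^{12}\}\ge1+\tfrac\eta2,\qquad\text{(II)}\ \ \mathbb E\xi'\ge\tfrac\eta4,\qquad\text{(III)}\ \ \mathbb E\big[\xi\,\mathbb I(\xi>\nu^{22})\big]\ge\tfrac\eta4 .$$

*Type I.* By the Chernoff bound and a union bound, there are $O(\nu^{12}\log n)$ directions in $V$ whose average is at least $(1+\eta/4)a_i$ at every item $i$ of type I. The mover names such a list, which the seller can find by exhaustive search. Its average is the direction for the next step.

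*Type III.* Such an item has $\mathbb Ev_i^2\ge a_i^2\nu^{22}\eta/4\ge\eta\nu^{-28}/4$. Since $\mathbb E\|v\|^2\le1$, there are at most $4\nu^{28}/\eta$ of them. The mover privately sets these items aside, in $X_t$ if she is the seller and in $Y$ if he is the customer.

*Type II.* We construct a test for this step. Draw $\nu^2$ independent directions from $\pi$, and let $a'$ be their entrywise maximum divided by $\nu$. Then $\|a'\|\le1$.

For each possible tuple, take the function $Q$ of Lemma 5 with direction $a'$, an accuracy $\delta''$ chosen below, and the following weights on $\mathcal C$:

- if the seller moves, $\mu_t$ is her probability of drawing that tuple, taken to be zero when $A_t$ is stuck;
- if the customer moves, $\mu_t=\mathbb I(A_t\text{ stuck})$.

Let $P_1$ be a $(\nu^{-4},1/2)$-amplifier and $P_2$ an $(\eta\nu^{-20}/32,\delta')$-amplifier. Their degrees are $d_1=O(\nu^2)$ and $d_2=\tilde O(\nu^{10})$. The test is
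$$J=P_2\big(\mathbb E_{\text{tuple}}\,P_1(Q)\big)\in[0,1].$$
There are $2^{\tilde O(\nu^2)}$ tuples, and $P_1(Q)$ has cost $\tilde O(\nu^2)$. By Lemma 1, $J$ has cost $\tilde O(\nu^{12})$. With $\delta''=\delta'/(d_1d_2)^2$, Lemma 2 and Lemma 5(ii) give
$$\sum_{t\in\mathcal C:\ A_t\cap B=\emptyset}J(t,B)\le\delta'|\mathcal C|,\tag{6}$$
where $J=0$ if both sets are stuck.

Now suppose that $i\in A_t\cap B$ has type II. Let $\xi^*$ be the maximum of the $\nu^2$ sampled copies of $\xi'$. Then
$$\mathbb E\xi^*\ge\tfrac12\int_0^\infty\min\{1,\nu^2\,\mathbb P(\xi'>y)\}\,dy\ge\eta\nu^2/8 .$$
To see the last inequality, suppose first that $\nu^2\mathbb P(\xi'>0)\ge1$. Then the integral is at least $\nu^{12}$. Otherwise it equals $\nu^2\mathbb E\xi'$.

We have $a'_i\ge\xi^*\nu^{-26}$, which is at least $\nu^{-25}$ whenever $\xi^*>0$. Lemma 5(i) gives $Q\ge\xi^*\nu^{-26}/2$. Since $\xi^*\le\nu^{22}$,
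$$P_1(Q)\ge\tfrac12\min\{1,\nu^4Q\}\ge\xi^*\nu^{-22}/4 .$$
Thus $\mathbb E\,P_1(Q)\ge\eta\nu^{-20}/32$, and so $J\ge1-\delta'$.

*Output.* After $L$ steps, $X_t\subseteq A_t$ and $Y\subseteq B$ have size $O(\nu^{28}\log n)$. Apply Theorem 3 with accuracy $\delta'$ within each final cell, obtaining a function $F^*$ of cost $\tilde O(\nu^{12})$. Output
$$F=F^*\prod_{\text{steps}}(1-J).$$
The protocol exchanges $\tilde O(\nu^{12})$ bits, so $F$ has cost $\tilde O(\nu^{12})$.

*Error.* The product lies in $[0,1]$. At a total price of $\delta'T$, we may therefore replace $F^*$ by $\mathbb I(X_t\cap B=\emptyset,\ A_t\cap Y=\emptyset)$.

Suppose that $i\in A_t\cap B$ and the protocol has not already output $0$. The item cannot have type I in all $L$ steps, because $a_i$ would then exceed $1$. At the first step in which it does not have type I, we still have $a_i\ge\nu^{-25}$, so it has type II or III. The output is then at most $\delta'$ or equal to zero, respectively. These periods contribute error at most $\delta'T$.

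If $A_t\cap B=\emptyset$, the error is at most the sum over steps of $J+\mathbb I(\text{both sets are stuck})$. By (6) and Proposition 1, these periods contribute at most $2L\delta'T$.

The total error is at most $(2L+2)\delta'T=\delta T$. ∎
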